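\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumerate,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\defn}[1]{{\bf #1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\acl}{acl}
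\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\begin{document}
\title{Asymmetric Elekes-Szabó for sets of arbitrary sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite set $D$ of bounded complexity correspondences between complex curves has $O(|D|^{1-\eta}\sqrt{|A||B|}+|D|)$ incidences with any finite product $A\times B$, unless a large part of $D$ comes from the action of a solvable algebraic group. No relation between the sizes of $A$, $B$ and $D$ is assumed. For curves, this identifies the affine group as the only reason for the hypothesis $|D|\geq|A|^\eps$ in the asymmetric Elekes-Szabó theorem of Bays and Zou. In particular, $|f(A,B)|\gg|A||B|^c$ with $c>0$ absolute, unless the polynomial $f$ has an explicit form coming from the affine group, in which case no such bound holds. The proof combines a bound on rich curves of large degree with an analysis of the ramification of long compositions.
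\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
For $f\in\C[x,y]$ and finite sets $A,B\subseteq\C$, let $f(A,B)$ be the image of $A\times B$. By the Elekes-Rónyai theorem \cite{ER}, when $|A|=|B|$ this set is much larger than $A$, except if $f$ is \defn{additive} or \defn{multiplicative}, meaning $f=g(h(x)+k(y))$ or $f=g(h(x)k(y))$. Elekes and Szabó found the corresponding statement for surfaces.

\begin{fact}[Elekes-Szabó \cite{ES}]\label{f:ES}
Let $S\subseteq\C^3$ be an irreducible surface which projects dominantly to each co-ordinate plane. Suppose $S$ is not in co-ordinatewise correspondence (Definition~\ref{d:family}) with the graph of addition in a connected one-dimensional algebraic group. Then for some $\eta>0$, any product of three sets of size at most $n$ contains $O(n^{2-\eta})$ points of $S$.
\end{fact}

We are interested in the asymmetric situation, where $B$ is a small set of maps $f(\cdot,b)$ acting on a large set $A$. The bounds of \cite{RSS,RSZ,SoZ} are non-trivial only when $|B|$ exceeds about $|A|^{1/2}$. Bays and Zou reached arbitrarily small powers.

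\begin{fact}[Bays-Zou \cite{BZ}]\label{f:BZ}
If $f$ is neither additive nor multiplicative, $\eps>0$, and $|A|\geq|B|\geq|A|^\eps$ with $|A|$ large enough, then $|f(A,B)|\geq|A|^{1+\eta}$ where $\eta=2^{-O(1/\eps)}$.
\end{fact}

Their main theorem is a qualitative statement of this kind for families of algebraic correspondences. There too the number of correspondences must be at least $|A|^\eps$, as it must in the incidence bound for group actions of Jing and Zou \cite{JZ}.

Some restriction is unavoidable. The polynomial $xy+y^2$ is neither additive nor multiplicative, but the maps $x\mapsto bx+b^2$ lie in the affine group. This group is amenable, so any finite number of these maps nearly preserve some large finite set. Murphy \cite{Mur} used this observation to disprove a conjecture of Solymosi on rich lines in grids. We show that there is no other obstruction. Call $f$ \defn{affine} if
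\[f(x,y)=g\bigl(r(y)\,(k(y)h(x)+l(y))^m\bigr)\]
for some $g,h,k,l,r\in\C[t]$ and $m\geq1$. This includes the additive and multiplicative polynomials.

\begin{theorem}\label{t:ER}
There is an absolute constant $c>0$ with the following property. If $f\in\C[x,y]$ is not affine, then there is $C$ depending only on $\deg f$ such that
\[|f(A,B)|\geq C^{-1}|A||B|^c\]
for all finite $A,B\subseteq\C$ of size at least $C$. If $f$ is affine, then for every finite $B$ there are arbitrarily large $A$ with $|f(A,B)|\leq2|A|$.
\end{theorem}

For example, any sufficiently large fixed number of the maps $x\mapsto x^2+bx$ will expand every large finite subset of $\C$ by a factor of $100$. When $|B|=|A|^\eps$ and $f$ is not affine, the theorem replaces the exponent $2^{-O(1/\eps)}$ of Fact~\ref{f:BZ} by $c\eps$, which is optimal up to the value of $c$.

For surfaces, the exceptions are those which, up to finite correspondences, describe a one-parameter family of elements of a solvable algebraic group acting on a curve. We call these \defn{solvable} (Definition~\ref{d:family}). The middle co-ordinate is the parameter.

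\begin{theorem}\label{t:ES}
Let $S\subseteq\C^3$ be an irreducible surface which projects dominantly to each co-ordinate plane. If $S$ is not solvable, then for all finite $A,D,B\subseteq\C$,
\[|S\cap(A\times D\times B)|\leq C\bigl(|D|^{1-c}\sqrt{|A||B|}+|A|+|B|+|D|\bigr),\]
where $c>0$ is absolute and $C$ depends only on $\deg S$. If $S$ is solvable, no such bound holds for any $c,C>0$.
\end{theorem}

Our main theorem allows any number of parameters. Let $W_1,W_2$ be irreducible complex curves, let $V$ be a variety of dimension $r\geq1$, and let $U\subseteq W_1\times V\times W_2$ be a constructible set such that each fibre $U_d\subseteq W_1\times W_2$ is a finite-to-finite relation. Say that a finite set $D\subseteq V$ is \defn{$\eps$-solvable} if $U$ contains a solvable family over some irreducible subvariety $V'\subseteq V$ with $|D\cap V'|\geq|D|^{1-\eps}$.

\begin{theorem}\label{t:main}
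There are an absolute constant $c>0$, and a constant $C$ depending only on the complexity of $W_1,W_2,V,U$, such that the following holds. If $0<\eps\leq1$ and $D\subseteq V$ is a finite set which is not $\eps$-solvable, then for all finite $A\subseteq W_1$ and $B\subseteq W_2$,
\[|U\cap(A\times D\times B)|\leq C\bigl(|D|^{1-c\eps/r}\sqrt{|A||B|}+|D|\bigr).\]
\end{theorem}

Every solvable family is a true exception (Proposition~\ref{p:converse}); for the non-abelian ones, \cite{BZ} gives a saving when $|D|\geq|A|^\eps$, and we add nothing to that. The theorem of Bays and Zou also covers sets in general position on varieties of higher dimension. We treat only curves, and Example~\ref{e:higher} shows that without a size condition, algebraic groups no longer account for all exceptions in higher dimension.

The argument of \cite{BZ} composes the correspondences a bounded number of times. We must compose them about $\log|A|/\log|D|$ times, so that neither the degree nor the number of parameters stays bounded. Our first step is to show that an $n\times n$ grid supports at most $n^5$ very rich curves, even when their degree is a small power of $n$. So if $D$ nearly preserves a finite set, long compositions must often coincide. For real curves of bounded degree, a bound of this kind follows from work of Sharir and Zahl \cite{ShZ}, and we take from there and from \cite{ESZ} the idea of lifting curves to the space of $1$-jets.

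The second step shows that, unless the family comes from a group, ramification prevents these coincidences. We work in the generic graph of Krishnamoorthy \cite{Kri}; see also \cite{Bel} on exactly invariant finite sets, and \cite{Coh} on freeness of particular groups of algebraic functions. The difficulty is that ramification created at one step may be cancelled much later, when one branch point is carried onto another. The key observation is that the branch points which do this trace out a much smaller nearly preserved set, so that cancellation is rare in a minimal counterexample. We measure minimality by entropy, in the spirit of \cite{GGMT}.

This leaves families of Möbius transformations. For these, Becker and Breuillard \cite{BB} prove a uniform spectral gap. We need a power saving, and we include a direct argument. Its use of the product formula follows Breuillard's height gap theorem \cite{Bre} and the proof of that theorem by Chen, Hurtado and Lee \cite{CHL}.

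\subsection{Structure of the paper}
\S\ref{s:prelim} fixes terminology, and \S\ref{s:rich} proves the bound on rich curves. In \S\ref{s:recog} we show that a non-solvable family is either ramified or Möbius. These two cases are handled in \S\ref{s:ram} and \S\ref{s:mob}. Theorems~\ref{t:ES} and~\ref{t:main} are deduced in \S\ref{s:main}. Finally, \S\ref{s:poly} proves Theorem~\ref{t:ER} and a version for arbitrary sets of polynomials of bounded degree.

\section{Preliminaries}\label{s:prelim}
\subsection{Notation}
Varieties are quasi-projective over $\C$, and subvarieties are closed. The \defn{complexity} of a constructible set is a bound on the ambient dimension and on the number and degrees of the polynomials defining it. A map has the complexity of its graph. Each section specifies what the constants in $O(\cdot)$ and $\ll$ may depend on.

We work over a countable algebraically closed field $k_0\leq\C$ over which the varieties under discussion are defined, and we enlarge it when convenient. Genericity and independence are over $k_0$. We write $\acl(a)$ for the algebraic closure of $k_0(a)$, and $a\sim b$ if $\acl(a)=\acl(b)$.

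\subsection{Families}
\begin{definition}\label{d:family}
Let $W_1,W_2$ be irreducible curves and $V$ an irreducible variety. A \defn{family} over $V$ is an irreducible locally closed set $U\subseteq W_1\times V\times W_2$ of dimension $\dim V+1$ which dominates both $W_1\times V$ and $V\times W_2$. In the following, $(a,d,b)\in U$ is generic over a large enough $k_0$.
\begin{itemize}
\item $U$ is in \defn{co-ordinatewise correspondence} with a family $U'$ if some generic $(a',d',b')\in U'$ satisfies $a\sim a'$, $d\sim d'$ and $b\sim b'$.
\item $U$ is \defn{solvable} if there are a homogeneous space $(G,Z)$, which is either a connected one-dimensional algebraic group acting on itself or $\AGL_1$ acting on $\mathbb{A}^1$, and elements $g\in G$ and $z\in Z$, such that $a\sim z$, $g\in\acl(d)$ and $b\sim g*z$.
\end{itemize}
\end{definition}

A family over a point is solvable, and solvability is preserved by co-ordinatewise correspondence. We first prove our bounds for sets $D$ in general position, in the following sense.

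\begin{definition}
A set $D\subseteq V$ \defn{avoids} $\B\subseteq V^{12}$ if $|D|\geq12$ and no tuple of distinct elements of $D$ lies in $\B$. A family $U$ over $V$, with $\dim V\geq1$, is \defn{$c$-expanding} if there are a proper subvariety $\B\subseteq V^{12}$ and a constant $C$ such that
\[|U\cap(A\times D\times B)|\leq C\bigl(|D|^{1-c}\sqrt{|A||B|}+|D|\bigr)\]
for all finite $A,D,B$ such that $D$ avoids $\B$.
\end{definition}

We always take $\B$ to contain the tuples with a repeated entry.

\begin{lemma}\label{l:transfer}
A family $U$ in co-ordinatewise correspondence with a $c$-expanding family $U'$ is $c$-expanding.
\end{lemma}
\begin{proof}
Let $R_1,R,R_2$ be the loci of $(a,a')$, $(d,d')$, $(b,b')$. The following holds for generic $d$, and hence for all $d$ outside a proper subvariety $V_0$: the relation $R$ relates $d$ to a fixed number $l$ of points $d'$, and all but boundedly many points of $U_d$ are related by $R_1\times R_2$ to a point of one of these $U'_{d'}$.

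Let $\B'$ be the subvariety for $U'$. Let $\B$ be the closure of the set of tuples which have an entry in $V_0$ or are related to a point of $\B'$. It is proper, since a generic tuple is related only to generic tuples. If $D$ avoids $\B$, the points related to $D$ form $l$ sets of size $|D|$ avoiding $\B'$. As $R_1$ and $R_2$ are finite-to-finite, the bound for $U'$ gives the bound for $U$.
\end{proof}

\section{Rich curves of large degree}\label{s:rich}
In this section we prove the following.

\begin{theorem}\label{t:rich}
There is an absolute constant $C_0$ such that the following holds for all integers $\Delta\geq2$ and $n\geq\Delta^{C_0}$. If $A,B\subseteq\C$ have size at most $n$, then at most $n^5$ irreducible plane curves of degree at most $\Delta$ contain $n/\Delta$ or more points of $A\times B$.
\end{theorem}

Implied constants in this section are absolute. Replacing $\Delta$ by a fixed power, we may assume that $\Delta$ is large. We take $C_0$ so large that every quantity of the form $\Delta^{O(1)}$ below is at most $n^{1/100}$.

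\subsection{Isotropic position}
The following is known as Forster's theorem \cite{For}. Over $\C$ it is a case of the Kempf-Ness theorem \cite{KN}, since the hypothesis is stability of a tuple of points of projective space.

\begin{fact}\label{f:forster}
Let $(v_i)$ be a finite sequence of non-zero vectors in $\C^L$, such that the proportion of them in any proper non-zero subspace $W$ is less than $\dim W/L$. Then there is $T\in\GL_L(\C)$ such that the unit vectors $u_i=Tv_i/\|Tv_i\|$ satisfy $\E_i\,u_iu_i^*=I/L$.
\end{fact}

If $N$ unit vectors $u_i$ span a space of dimension at most $L$, then Cauchy-Schwarz applied to the eigenvalues of $\sum u_iu_i^*$ gives
\begin{equation}\label{e:rank}
\sum_{i,j}|\langle u_i,u_j\rangle|^2\geq N^2/L.
\end{equation}
Equality holds for the vectors of Fact~\ref{f:forster}.

\subsection{Algebraic functions on a disc}
Say that a function $\psi$ has \defn{degree at most $\nu$} if $F(x,\psi(x))=0$ for some non-zero polynomial $F$ of degree at most $\nu$. Write $\mathbb{D}(a,R)$ for the open disc with centre $a$ and radius $R$.

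\begin{lemma}\label{l:const}
If $\psi$ is holomorphic without zeros on $\mathbb{D}(a,R)$ and has degree at most $\nu$, then $\psi(x)=(1+O(\nu|x-a|/R))\psi(a)$ for $|x-a|\leq R/2\nu$.
\end{lemma}
\begin{proof}
If $\psi$ is not constant, it takes each value at most $\nu$ times, so the image of $\log\psi$ contains no disc of radius $\pi(\nu+1)$. By the Bloch-Landau theorem, $|\psi'/\psi|\ll\nu/R$ on $\mathbb{D}(a,R/2)$.
\end{proof}

The next lemma is our substitute for Rolle's theorem.

\begin{lemma}\label{l:rolle}
Let $\nu$ be large, and let $h$ be holomorphic on $\mathbb{D}(a,R)$ of degree at most $\nu$. Suppose $h(a)=0\neq h'(a)$, and $h$ has another zero within distance $R/\nu^6$ of $a$. Then $h$ has a zero $x_1$ with $|h'(x_1)-h'(a)|>|h'(a)|/10$.
\end{lemma}
\begin{proof}
Normalise so that $a=0$, $R=1$ and $h'(0)=1$, and suppose not. Then the zeros of $h$, of which there are at most $\nu$, are simple. Write $h(x)=x\psi(x)\prod_i(1-x/x_i)$, where $\psi$ has no zeros, has degree at most $2\nu^2$, and satisfies $\psi(0)=1$. By Lemma~\ref{l:const}, $|\psi(x)|\geq0.9$ for $|x|\leq\nu^{-3}$.

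We claim that the real polynomial $\Pi(t)=\prod_i(1-t/|x_i|)$ satisfies $|\Pi|\leq1$ on $[0,\nu^{-3}]$. This is clear if $t\leq\min|x_i|$ or $\Pi(t)=0$. Otherwise the circle $|x|=t$ encloses at least two poles of $1/h$, and each residue has real part at least $0.9$. Since $|h|\geq0.9t|\Pi(t)|$ on this circle, the residue theorem gives $1.8\leq(0.9|\Pi(t)|)^{-1}$, proving the claim.

Markov's inequality for derivatives of polynomials now gives $\sum_i|x_i|^{-1}=|\Pi'(0)|\leq2\nu^5$. But some $|x_i|^{-1}$ is at least $\nu^6$.
\end{proof}

\subsection{Lacunary sets}
Call $A'\subseteq\C$ \defn{lacunary} if, for some $x_0\notin A'$, it has at most one point in each of the dyadic annuli $2^j\leq|x-x_0|<2^{j+1}$, $j\in\Z$.

\begin{lemma}\label{l:lac}
If $A'\subseteq A$ is lacunary, then at most $n^4$ irreducible curves of degree at most $\Delta$ contain $n^{2/3}$ or more points of $A'\times B$.
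\end{lemma}
\begin{proof}
Assume $x_0=0$, and ignore the at most $2n$ axis-parallel lines. Let $\sum_iF_i(y)x^i=0$ be one of the curves. At each of its points $(a,b)\in A'\times B$, the two largest terms are non-zero and within a factor $\Delta$ of each other. So for some $i<j$,
\[(j-i)\log|a|=\log|F_i(b)/F_j(b)|+O(\Delta).\]
Ignore the points with $b=0$, and let $y_0$ be a root of $yF_i(y)F_j(y)$ closest to $b$. For any root $y_1$, the distance $|b-y_1|$ is within a factor $2$ of $\max(|b-y_0|,|y_0-y_1|)$. There are $O(\Delta^4)$ possibilities for $i$, $j$, $y_0$ and the set of roots with $|y_0-y_1|\leq|b-y_0|$. So $\gg n^{2/3}/\Delta^4$ of the points satisfy a single relation
\[l\log|a|=l'\log|b-y_0|+\mathrm{const}+O(\Delta),\]
with integers $1\leq l\leq\Delta$ and $|l'|\leq\Delta$.

Among their second co-ordinates, let $b_0$ be closest to $y_0$. The points with $|b-y_0|\leq2|b_0-y_0|$ have $\log|a|$ in an interval of length $O(\Delta)$, so there are $O(\Delta^2)$ of them. For the others, $\log|b-y_0|=\log|b-b_0|+O(1)$. Hence, if $(a_1,b_1)$ is one of the others, the curve has at least $n^{3/5}$ points in
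\[\Bigl\{(a,b)\in A'\times(B\setminus\{b_0\}):\Bigl|\,l\log\Bigl|\frac a{a_1}\Bigr|-l'\log\Bigl|\frac{b-b_0}{b_1-b_0}\Bigr|\,\Bigr|\leq\Delta^2\Bigr\}.\]
There are $O(\Delta^2n^3)$ sets of this form, each of size $O(\Delta^2n)$. By Bézout's theorem, $\lceil n^{1/2}\rceil$ curves associated with the same set would cover at least $n^{1.1}-\Delta^2n$ of its points, which is impossible. So there are $O(\Delta^2n^{7/2})$ curves.
\end{proof}

\subsection{Counting nearly tangent pairs}
\begin{proof}[Proof of Theorem~\ref{t:rich}]
Suppose there are more than $n^5$ such curves. Remove lacunary subsets of size at least $n^{3/4}$ from $A$ for as long as possible. At most $n^{1/4}$ sets are removed, so by Lemma~\ref{l:lac} all but $n^{17/4}$ of the curves lose at most $n^{11/12}$ points. We may therefore assume that
\begin{equation}\label{e:nonlac}
\text{$A$ meets at most $n^{3/4}$ of the dyadic annuli about any point,}
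\end{equation}
and that we have a set $\mathcal{C}$ of at least $n^4$ curves, none an axis-parallel line, with the following property. Each $\gamma=\{F=0\}\in\mathcal{C}$ has a set $I_\gamma$ of exactly $r=\lceil n/2\Delta\rceil$ points in $A\times B$ at which $F_y\neq0$. In particular $|A|,|B|\geq n/2\Delta^2$.

Near $p=(a,b)\in I_\gamma$, the curve is the graph of a function $f$. We call $(a,b,f'(a))$ the \defn{jet} of $\gamma$ at $p$. Let $E=\Delta^{21}$ and $L=\binom{E+3}3$.

\begin{claim}\label{c:ode}
Let $Q(x,y,z)\neq0$ have degree at most $E$. At most $n^2$ curves in $\mathcal{C}$ satisfy $Q(x,y,y')=0$ identically. For each other $\gamma$, the polynomial $Q$ vanishes on its jets at no more than $E\Delta^2$ points of $I_\gamma$.
\end{claim}
\begin{proof}
The second statement is Bézout's theorem for $F$ and $F_y^EQ(x,y,-F_x/F_y)$. For the first, consider an irreducible factor $Q_0$ of $Q$. If it does not involve $z$, it accounts for at most one curve. Otherwise the resultant $\delta(x,y)$ of $Q_0$ and $\partial_zQ_0$ is non-zero of degree at most $2E^2$, and at most $E$ solutions of $Q_0(x,y,y')=0$ pass through any point with $\delta\neq0$. For all but $2E^2$ curves, at least half the points of $I_\gamma$ have $\delta\neq0$. So $Q_0$ accounts for at most $2E^2+2En^2/r\leq n^2/E$ curves.
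\end{proof}

So any such $Q$ vanishes on a proportion less than $1/L$ of the jets. By Fact~\ref{f:forster}, there is a basis $Q_1,\ldots,Q_L$ of the polynomials of degree at most $E$ with the following property. Let $v_{\gamma,p}$ be the value of $(Q_1,\ldots,Q_L)$ at the jet of $\gamma$ at $p$, scaled to have length $1$, and let $S_\gamma=\E_{p\in I_\gamma}v_{\gamma,p}v_{\gamma,p}^*$. Then $\E_\gamma S_\gamma=I/L$.

By Claim~\ref{c:ode}, $S_\gamma$ has rank at most $2E\Delta^2$. This rank is the average over $p$ of $v_{\gamma,p}^*S_\gamma^{-1}v_{\gamma,p}$, the inverse being taken on the image. So at least half of the points $p\in I_\gamma$ satisfy $v_{\gamma,p}v_{\gamma,p}^*\leq4E\Delta^2S_\gamma$ as Hermitian forms. Call these points \defn{typical} for $\gamma$.

Say $\gamma$ and $\tilde\gamma$ are \defn{nearly tangent} if some point $p$ typical for both has $|\langle v_{\gamma,p},v_{\tilde\gamma,p}\rangle|\geq\frac12$. In that case $\tr(S_\gamma S_{\tilde\gamma})\gg E^{-2}\Delta^{-4}$. This trace is non-negative and has average $1/L$ over $\mathcal{C}^2$, so
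\begin{equation}\label{e:fewtangent}
\text{the proportion of nearly tangent pairs is }O(\Delta^4/E)=O(\Delta^{-17}).
\end{equation}
The rest of the proof contradicts this.

Discard the at most $Ln^2$ curves which satisfy some $Q_l(x,y,y')=0$. For a branch $f$ of a remaining curve $\gamma$, consider $Q_l(x,f(x),f'(x)+\zeta)$ as a polynomial in $\zeta$. Its roots are non-zero algebraic functions of $x$. Taking resultants, we find $\nu=\Delta^{O(1)}$, with $\nu\geq E^3$, which bounds the degrees of all these roots and of all differences of branches of two curves. We may also assume that each $\gamma$ has a non-empty set $\Sigma_\gamma\subseteq\C$ of at most $\nu$ points, such that on any disc missing $\Sigma_\gamma$ the branches of $\gamma$ are holomorphic, and the leading coefficients and roots of these polynomials are holomorphic without zeros. Let $R_\gamma(a)$ be the distance from $a$ to $\Sigma_\gamma$.

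\begin{claim}\label{c:tangent}
Let $p=(a,b)$ be typical for $\gamma$ and $\tilde\gamma$, with branches $f$ and $\tilde f$ at $p$, and let $R=\min(R_\gamma(a),R_{\tilde\gamma}(a))$. If $f(a')=\tilde f(a')$ for some $a'$ with $0<|a'-a|\leq R/\nu^8$, then $\gamma$ and $\tilde\gamma$ are nearly tangent.
\end{claim}
\begin{proof}
Let $h=f-\tilde f$ and $s=h'(a)$. If $s=0$ then the jets are equal. Otherwise Lemma~\ref{l:rolle} gives a zero $x_1\in\mathbb{D}(a,R/\nu^2)$ of $h$ such that $\delta:=h'(x_1)-s$ satisfies $|s|\leq10|\delta|$.

Fix $l$, and let $\zeta_i(x)$ and $\tilde\zeta_i(x)$ be the roots associated with $Q_l$ for $f$ and $\tilde f$. At any zero of $h$, the $\tilde\zeta_i$ are a permutation of the $\zeta_i+h'$. By Lemma~\ref{l:const}, each root changes by a factor $1+O(1/\nu)$ between $a$ and $x_1$. Comparing the two zeros, we obtain a permutation $\sigma$ such that
\[\zeta_{\sigma i}(a)=\zeta_i(a)+\delta+O\bigl((|\zeta_i(a)|+|\delta|)/\nu\bigr)\quad\text{for all }i.\]
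If $|\zeta_i(a)|\leq E^2|\delta|$, then each of the at most $E$ steps around the cycle of $i$ adds $(1+O(1/E))\delta$, which is absurd. So all $|\zeta_i(a)|$ exceed $E^2|s|/10$. The ratio of the values of $Q_l$ at the two jets is therefore $\prod_i(1+s/\zeta_i(a))=1+O(1/E)$. This holds for every $l$, and the claim follows.
\end{proof}

It remains to produce many pairs as in Claim~\ref{c:tangent}. Let $m=\lfloor n/\Delta^6\rfloor<|A|$. Apply Fact~\ref{f:forster} to the vectors $(1,a,\ldots,a^{m-1})$, any $m$ of which are independent, to obtain unit vectors $u_a$ for $a\in A$. Define $u'_b$ for $b\in B$ in the same way. For $p=(a,b)$ and $p'=(a',b')$, define the weight
\[\omega(p,p')=|\langle u_a,u_{a'}\rangle|^2\,|\langle u'_b,u'_{b'}\rangle|^2.\]
The total weight of all pairs is $|A|^2|B|^2/m^2\ll\Delta^{12}n^2$.

Fix a remaining curve $\gamma$, and cut $\C$ along parallel rays from the points of $\Sigma_\gamma$ in a random direction. For $a\notin\Sigma_\gamma$, the closed disc of radius $R_\gamma(a)/\nu^8$ about $a$ meets a ray with probability at most $\nu^{-7}$. The complement of the rays is simply connected, and $\gamma$ has at most $\Delta$ branches over it. So we can find a set $J_\gamma$ of $\gg n/\Delta^2$ typical points, all on one branch, whose discs miss the rays. Call a pair of distinct points $(a,b),(a',b')\in J_\gamma$ \defn{short} for $\gamma$ if $|a-a'|\leq R_\gamma(a)/\nu^8$.

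\begin{claim}
The short pairs for $\gamma$ have total weight at least $n$.
\end{claim}
\begin{proof}
The vectors $u_a\otimes u'_b$ with $(a,b)\in J_\gamma$ span a space of dimension at most $2m\Delta$, by Bézout's theorem. By \eqref{e:rank}, the pairs from $J_\gamma$ have weight $\gg\Delta n$. The diagonal contributes at most $n$.

For $x_0\in\Sigma_\gamma$ and $j\in\Z$, let $\psi_a$ be the unit vector in the direction of $(2^j,a-x_0)$. The vectors $u_a\otimes\psi_a$ span a space of dimension at most $m+1$, so \eqref{e:rank} gives
\[\sum_{a,a'\in A}|\langle u_a,u_{a'}\rangle|^2\bigl(1-|\langle\psi_a,\psi_{a'}\rangle|^2\bigr)\leq\frac{|A|^2}m-\frac{|A|^2}{m+1}\ll\Delta^{12}.\]
Suppose $|a-a'|>R_\gamma(a)/\nu^8$. Choosing $x_0$ closest to $a$, and $j$ with $2^j\leq|a-x_0|<2^{j+1}$, we have $1-|\langle\psi_a,\psi_{a'}\rangle|^2\gg\nu^{-16}$. By \eqref{e:nonlac}, at most $\nu n^{3/4}$ pairs $(x_0,j)$ occur. So the off-diagonal pairs which are not short have weight $O(\nu^{17}\Delta^{12}n^{3/4})\leq n$.
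\end{proof}

Let $t(p,p')$ be the number of curves for which $(p,p')$ is short. Then $\sum\omega t\gg n|\mathcal{C}|$, so $\sum\omega t^2\gg|\mathcal{C}|^2/\Delta^{12}$ by Cauchy-Schwarz. Expand this last sum over pairs of curves. Equal curves contribute at most $n^2|\mathcal{C}|$ in total, which is negligible. Two distinct curves contribute at most $\Delta^4$, and by Claim~\ref{c:tangent} they contribute nothing unless they are nearly tangent. So the proportion of nearly tangent pairs is $\gg\Delta^{-16}$, contradicting \eqref{e:fewtangent}.
\end{proof}

\section{Recognising ramification}\label{s:recog}
In this section we show that a family which does not come from a group has ramification which moves with the parameters.

\subsection{The generic graph}
Call a family $U\subseteq X\times V\times Y$ \defn{standard} if:
\begin{itemize}
\item $X$ and $Y$ are smooth projective curves, $V$ is smooth, and $U$ is closed;
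\item every $U_d$ is an irreducible curve, whose degrees $\Delta_1$ over $X$ and $\Delta_2$ over $Y$ do not depend on $d$;
\item for generic $(a,d,b)\in U$, the field $k_0(a,d,b)$ is a regular extension of both $k_0(a)$ and $k_0(b)$.
\end{itemize}
Every family is in co-ordinatewise correspondence with a standard one. To see this, replace each of $k_0(a),k_0(d),k_0(b)$ by its relative algebraic closure in $k_0(a,d,b)$, choose models, and shrink $V$.

Let $U$ be standard, and let $\Omega$ be an algebraic closure of a rational function field in one variable over $\C$. The \defn{generic graph} is the bipartite graph with sides $X(\Omega)\setminus X(\C)$ and $Y(\Omega)\setminus Y(\C)$, having an edge from $x$ to $y$ labelled $d\in V$ whenever $(x,y)\in U_d(\Omega)$. Paths may repeat vertices. The group $\Aut(\Omega/\C)$ acts on this graph, transitively on each side.

A \defn{place} is a non-trivial valuation $w$ of $\Omega$ which is trivial on $\C$. A vertex $x$ has a value $x(w)$ in $X(\C)$ or $Y(\C)$. If $t\in\C(x)$ is a local parameter at this value, then $w$ is induced by an embedding of $\Omega$ in the Puiseux series in $t$. Let $\OO_w(x)=\Omega\cap\C[[t]]$, which is the closure in $\Omega$ of the valuation ring of $\C(x)$.

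We say that $w$ \defn{separates} vertices $x$ and $x'$ if $\OO_w(x)\neq\OO_w(x')$. Equivalently, $\C(x,x')$ is ramified at $w$ over $\C(x)$ or over $\C(x')$. Note that $w$ then separates any third vertex from at least one of $x$ and $x'$.

\begin{definition}
A standard family is \defn{ramified} if there are a dense open set $U^\circ\subseteq U$, a constructible set $\Gamma\subseteq V^6\times X$ with finite fibres over $V^6$, and a proper subvariety $\B\subseteq V^{12}$, such that for all $(d_1,\ldots,d_{12})\notin\B$:
\begin{enumerate}[(R1)]
\item $U^\circ_{d_1}$ is non-empty and étale over $X$ and $Y$, and $U^\circ_{d_1}\cap U^\circ_{d_2}\cap U^\circ_{d_3}=\emptyset$;
\item for every path $(x_0,\ldots,x_6)$ starting on the side of $X$ with labels $\bar d=(d_1,\ldots,d_6)$, some place $w$ separates $x_0$ and $x_6$ and has $x_0(w),x_6(w)\in\Gamma_{\bar d}$;
\item $\Gamma_{(d_1,\ldots,d_6)}\cap\Gamma_{(d_7,\ldots,d_{12})}=\emptyset$.
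\end{enumerate}
A \defn{Möbius family} is one of the form $\{(z,d,g_dz)\}\subseteq\PP^1\times V\times\PP^1$, where $d\mapsto g_d$ is a morphism $V\to\SL_2$ and there is no $z$ for which $g_dz$ is independent of $d$.
\end{definition}

\subsection{A trichotomy}
\begin{fact}[Lie; see {\cite[Chapter~2]{Olv}}]\label{f:lie}
Let $\g\neq0$ be a finite-dimensional Lie algebra of holomorphic vector fields on a disc. Then $\dim\g\leq3$, and on some smaller disc there is a co-ordinate $z$ such that $\g$ is spanned by the fields $z^j\partial_z$ with $0\leq j<\dim\g$.
\end{fact}

\begin{proposition}\label{p:tri}
Every family is solvable, or is in co-ordinatewise correspondence with a ramified family or a Möbius family.
\end{proposition}
\begin{proof}
We may assume $U$ is standard. Call a complex point of $X$ or $Y$ \defn{fixed} if it is defined over $k_0$, and \defn{moving} otherwise. Call a path \defn{essential} if its labels are independent generics, and some place separates its two ends and gives both of them moving values.

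\begin{claim}
If there is an essential path of length at most $4$, then $U$ is ramified.
\end{claim}
\begin{proof}
Let $w$ be the place. Extend the path at an end with value $p$, by an edge whose label $d$ is generic over $p$ and the earlier labels. The value of this edge at $w$ is a generic point of $U$. So the new end has a moving value, and $w$ does not separate it from the old end. In this way we obtain an essential path $(x_0,\ldots,x_6)$ starting on the side of $X$, with labels $\bar d$.

The locus of this path over $\C$ is a curve defined over $\acl(\bar d)$. Since there are finitely many ramification points, $x_0(w),x_6(w)\in\acl(\bar d)$. Choose $\Gamma$ over $k_0$ such that $\Gamma_{\bar d}$ consists of the conjugates of these two points over $k_0(\bar d)$. These are all moving, so (R3) holds for a generic tuple.

In any path labelled $\bar d$, each edge is a generic point of $U$ which is independent from the preceding edges over its initial vertex. By the regularity condition, the type of the labelled path over $k_0$ is therefore uniquely determined. So the loci of all such paths are conjugate over $k_0(\bar d)$, and (R2) holds for a generic tuple.

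Since there are moving ramification points, $U_d$ is not constant. So for independent generics $d_1,d_2,d_3$, a point of $U_{d_1}\cap U_{d_2}\cap U_{d_3}$ is algebraic over each pair of the $d_i$. It is therefore fixed, and so is one of the finitely many points lying on every $U_d$. Removing these points from the locus where $U$ is étale over $X\times V$ and $V\times Y$, we obtain $U^\circ$ satisfying (R1) for a generic tuple.

Finally, (R1)--(R3) are constructible conditions, since the components and normalisations of curves of bounded complexity have bounded complexity. So they hold outside a proper subvariety.
\end{proof}

Suppose from now on that there is no essential path of length at most $4$. Near a general point $(a_0,d_0,b_0)$, write $U$ as the graph $b=\varphi_d(a)$ of a holomorphic family of biholomorphisms. For $d$ in a small ball about $d_0$ and $v\in T_dV$, let
\begin{equation}\label{e:xi}
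\xi_{d,v}=(\partial_v\varphi_d/\varphi_d')\,\partial_a.
\end{equation}
This is an algebraic vector field on a fixed disc about $a_0$. Choose independent generics $d_1,d_2,\ldots$ which are dense in the ball, and let $\g$ be the Lie algebra generated by all the $\xi_{d_i,v}$ with $i\geq1$.

\begin{claim}
$\dim\g\leq3$.
\end{claim}
\begin{proof}
Take $\Omega$ to be the field of algebraic Puiseux germs at $a_0$. Let $x$ be the vertex given by the identity of $X$, and let $y_i=\varphi_{d_i}\circ x$. We view $\g$ as a space of $\C$-derivations of $\Omega$.

For a derivation $\partial$ of $\C$ over $k_0$ and a vertex $z$, let $\partial^z$ be the unique extension of $\partial$ to $\Omega$ which kills $k_0(z)$. Every $v\in T_{d_i}V$ has the form $\partial d_i$, and implicit differentiation of the equations of $U$ gives $\xi_{d_i,v}=\partial^x-\partial^{y_i}$. If $\partial$ kills the label of an edge with ends $z$ and $z'$, then $\partial^z=\partial^{z'}$.

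Fix a place $w$. For a vertex $z$, choose a function $f$ over $k_0$ such that $t=f(z)-f(z(w))$ is a local parameter. On Puiseux series in $t$ we have
\[\partial^z\Bigl(\sum c_jt^j\Bigr)=\sum\partial(c_j)t^j-\partial\bigl(f(z(w))\bigr)\sum jc_jt^{j-1}.\]
So $\partial^z$ preserves $\OO_w(z)$, and if $z(w)$ is fixed then $\partial^z$ does not decrease valuations. We show that one of the following holds:
\begin{enumerate}[(a)]
\item no element of $\g$ decreases valuations at $w$;
\item for some vertex $z$, every element of $\g$ preserves $\OO_w(z)$.
\end{enumerate}
It suffices to check this on the generators. Let $p=x(w)$ and $q_i=y_i(w)$. If all these points are fixed then (a) holds, so suppose not.

If $z(w)$ is fixed and is related to a point $q$ by some generic $U_d$, then $z$ has a neighbour whose value is conjugate to $q$ over $k_0$, along an edge whose label is generic over all labels used so far. Indeed, we may conjugate $(d,q)$ over $k_0$, and $\Aut(\Omega/\C(z))$ is transitive on the places above $z(w)$.

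Using this, let $z=x$ if $p$ is moving, and otherwise let $z$ be a new neighbour of $x$ with a moving value. For each $i$, continue the path from $z$ through $x$ and $y_i$ as follows. If $q_i$ is moving, stop. Otherwise step to a new vertex with value conjugate to $p$, and if $p$ is fixed, take one more step to a vertex with a moving value. The resulting path has length at most $4$ and independent generic labels. It is not essential, so its last vertex $z'$ satisfies $\OO_w(z')=\OO_w(z)$. Given $\partial$, let $\tilde\partial$ agree with $\partial$ on $k_0(d_i)$ and kill the other labels of the path. Then $\partial^x-\partial^{y_i}=\tilde\partial^z-\tilde\partial^{z'}$, which preserves $\OO_w(z)$. So (b) holds.

Now suppose $\xi_1,\ldots,\xi_4\in\g$ are linearly independent. For $t\in\Omega\setminus\C$, let $W_t\neq0$ be the Wronskian of $\xi_1(t),\ldots,\xi_4(t)$ with respect to $t$. Replacing $t$ by $s$ multiplies it by $(ds/dt)^{4-6}$, so $\Phi_j=\xi_j(t)^2W_t$ does not depend on $t$. In case (a), taking $w(t)>0$ we have $w(\xi_j(t))\geq w(t)$ and $w(W_t)\geq-2w(t)$. In case (b), taking $t$ to be a local parameter for $z$, all the $\xi_j(t)$ are power series in $t$. Either way $w(\Phi_j)\geq0$. This holds at every place, so each $\Phi_j$ is a non-zero constant. Then $\xi_1/\xi_2$ is constant, a contradiction.
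\end{proof}

By continuity, $\g$ contains every $\xi_{d,v}$. If $\g=0$, then $U_d$ is constant and $U$ is solvable. Otherwise, after moving $a_0$, take the co-ordinate $z$ of Fact~\ref{f:lie}. Integrating \eqref{e:xi} shows that $\varphi_{d_0}^{-1}\circ\varphi_d$ lies in the local group generated by $\g$. So, with $\tilde z=z\circ\varphi_{d_0}^{-1}$, the family is given locally by
\[\tilde z(b)=g_d\,z(a),\]
where $g_d$ is a translation, an affine map or a Möbius map according as $\dim\g$ is $1$, $2$ or $3$.

If $\dim\g\geq2$, then $z$ is a ratio of two elements of $\g$, so $z$ and $\tilde z$ are algebraic. Hence $g_d$ is algebraic in $d$, being determined by three of its values. Thus $U$ is in co-ordinatewise correspondence with a family $\{(z,d',g_{d'}z)\}$, where $g_{d'}\in\SL_2$. Either this is a Möbius family, or changes of co-ordinate make all the $g_{d'}$ affine, and then $U$ is solvable.

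If $\dim\g=1$, then locally $\tilde z(b)=z(a)+t(d)$ with $t$ holomorphic and non-constant. The Chow point $e$ of the irreducible curve $U_d$ is locally determined by $t(d)$, so it ranges over a curve. The locus of $(a,e,b)$ is then a surface dominating each pair of factors. Taking preimages of arithmetic progressions under $z$, $t$ and $\tilde z$, we find $n^2$ of its points in a product of three sets of size at most $2n$. By Fact~\ref{f:ES}, applied after mapping the three curves to the line, it is in co-ordinatewise correspondence with addition in a one-dimensional group. As $e\in\acl(d)$, the family $U$ is solvable.
\end{proof}

\begin{remark}\label{r:uniform}
The varieties and maps witnessing the conclusion of Proposition~\ref{p:tri} can be taken of complexity bounded in terms of that of the family. Indeed, for witnesses of a given complexity, each alternative is a first-order condition. An ultraproduct of counterexamples would be a family over an ultrapower of $\C$. This field is isomorphic to $\C$, so the proposition and \L o\'s's theorem give a contradiction.
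\end{remark}

\section{Expansion for ramified families}\label{s:ram}
\begin{proposition}\label{p:ram}
There is an absolute $c>0$ such that every ramified family is $c$-expanding.
\end{proposition}

The proof occupies this section. Implied constants may depend on the complexity of the family and of $U^\circ$ and $\Gamma$. Let $\Delta=\max(\Delta_1,\Delta_2)$. Let $D$ avoid $\B$, and let $N=|D|$, which we may assume is large in terms of $c$ and these complexities.

\subsection{A minimal counterexample}
Let $\mathcal{E}=U^\circ\cap(X\times D\times Y)$. We view this as the set of labelled edges of a bipartite graph on $X(\C)\sqcup Y(\C)$. We speak of \emph{walks} in this graph, reserving \emph{paths} for the generic graph. Each point lies on at most $\Delta N$ edges, and by (R1) two points are joined by at most two edges.

For a finitely supported probability measure $\rho$ on $\mathcal{E}$, with $(a,d,b)$ distributed according to $\rho$, define
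\[\kappa(\rho)=2\log N-H(d\mid a)-H(d\mid b)=\E\log\bigl(N^2\rho(d\mid a)\rho(d\mid b)\bigr),\]
where $H$ is Shannon entropy. If $\rho_0$ is uniform on a set of $I$ edges between $A$ and $B$, then $H(d\mid a)\geq\log(I/\Delta|A|)$, and similarly for $b$. So
\[\kappa(\rho_0)\leq2\log\bigl(\Delta N\sqrt{|A||B|}/I\bigr).\]
Each $U_d\setminus U^\circ_d$ has $O(1)$ points. It is therefore enough to derive a contradiction from the existence of $\rho_0$ with $\kappa(\rho_0)\leq2c\log N-1$.

Let $s(\rho)$ be the least integer $s\geq1$ such that $\rho$ is supported on at most $N^s$ edges. Among the $\rho$ with $s(\rho)\leq s(\rho_0)$, choose one minimising $\kappa(\rho)-s(\rho)^{-1/2}$. This is possible because the supports have finitely many isomorphism types and the function is lower semicontinuous. Write $\kappa=\kappa(\rho)$ and $s=s(\rho)$. Then $\kappa\leq2c\log N$, and for integers $t\geq1$,
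\begin{equation}\label{e:minimal}
s(\rho')\leq4t\leq s/4\quad\Longrightarrow\quad\kappa(\rho')\geq\kappa+\frac1{4\sqrt t}.
\end{equation}

The derivative of $\kappa$ with respect to the mass of an edge $(a,d,b)$ is $\log(N^2\rho(d\mid a)\rho(d\mid b))$. By minimality this is constant on the support of $\rho$, so there we have
\begin{equation}\label{e:EL}
\rho(d\mid a)\rho(d\mid b)=e^\kappa/N^2.
\end{equation}
Write $\pi$ for the marginals of $\rho$ on $X$ and on $Y$. By \eqref{e:EL},
\begin{equation}\label{e:edge}
\rho(a,d,b)\leq N^{c-1}\sqrt{\pi(a)\pi(b)}.
\end{equation}
Summing over the edges at $a$ and using Cauchy-Schwarz, we get $\pi(a)\leq N^{c-1}\sqrt{2\Delta N\pi(a)}$. Hence
\begin{equation}\label{e:atom}
\pi(a)\leq N^{-1/2}.
\end{equation}
Next let $\alpha=\log(\Delta N\rho(a,d,b)/\pi(a))$ and $\beta=\log(\Delta N\rho(a,d,b)/\pi(b))$. Then $\E e^{-\alpha}\leq1$ and $\E e^{-\beta}\leq1$, so their negative parts have mean at most $1$. Also $\alpha+\beta\leq2c\log N+O(1)$ by \eqref{e:edge}. Therefore
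\begin{equation}\label{e:drift}
\E|\log\pi(a)-\log\pi(b)|=\E|\alpha-\beta|\leq3c\log N.
\end{equation}

\subsection{Returns of branch points}
Let $(a_i,d_i)_{i\in\Z}$ be the Markov random walk with $a_i\in X$ for even $i$ and $a_i\in Y$ for odd $i$, in which step $i$ is an edge labelled $d_i$ between $a_{i-1}$ and $a_i$ with law $\rho$. It is stationary under even shifts. The law of $d_i$ is $\rho(\cdot\mid a_{i-1})$ given the earlier steps, and $\rho(\cdot\mid a_i)$ given the later steps.

Each edge of $\mathcal{E}$ determines a germ of a biholomorphism. Composing these germs, a walk determines a path $(x_i)$ in the generic graph with the same labels, up to $\Aut(\Omega/\C)$. We call this its \defn{lift}. The locus of the lift passes through the walk, and the lift of a subwalk is the corresponding subpath.

We also need measures on places. For a vertex $x$ on the side of $X$ and a finite extension $F$ of $\C(x)$, give a place $w$ of $F$ the mass $m_x(w)=e_w(F/\C(x))/[F:\C(x)]$, where $e_w$ is the ramification index. This is compatible with enlarging $F$, so we may always assume that $F$ contains the vertices under consideration. The places with a given value $x(w)$ have total mass $1$. On the side of $Y$ we use the same formula multiplied by $\Delta_2/\Delta_1$. Then adjacent vertices give the same mass to any place which does not separate them.

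Call $w$ \defn{ordinary} at step $i$ if $x_{i-1}(w)$, $d_i$ and $x_i(w)$ form an edge of $\mathcal{E}$. In that case $w$ does not separate $x_{i-1}$ and $x_i$. Let $\Sigma\subseteq X\sqcup Y$ consist of the co-ordinates of the points of $U_d\setminus U^\circ_d$ for $d\in D$, together with the sets $\Gamma_{\bar d}$ for $\bar d\in D^6$. So $|\Sigma|\ll N^6$. For $u\geq0$, define the random variable
\[\omega_{j,u}=m_{x_j}\left\{w:\begin{array}{l}x_j(w)\in\Sigma,\ w\text{ is not ordinary at step }j-u,\\ w\text{ is ordinary at steps }j-u+1,\ldots,j\end{array}\right\}.\]
On this set $m_{x_j}=m_{x_{j-u}}$, and $x_{j-u}(w)$ takes $O(1)$ values, all in $\Sigma$. In particular $\omega_{j,u}\ll1$.

\begin{lemma}\label{l:return}
Let $u\leq1300s$, and suppose $t:=\lfloor u/10^5\rfloor\geq4$. Then $\E\,\omega_{j,u}\ll N^6e^{-\sqrt t/8}$.
\end{lemma}
\begin{proof}
Let $\omega=\E\,\omega_{j,u}$, which we may assume is positive. Consider pairs consisting of a walk and a place in the set above, weighted by the probability of the walk times $m_{x_j}(w)/\omega$. This is a probability measure; write $\E'$ for its expectation, and put $p_i=x_i(w)$.

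For $j-t<i\leq j$, let $\rho_i$ be the law under this measure of the edge formed by $p_{i-1}$, $d_i$ and $p_i$. It is supported on edges of $\mathcal{E}$ within $t$ steps of $\Sigma$, of which there are at most $N^{7+2t}\leq N^{4t}$. As $4t\leq s/4$, we can apply \eqref{e:minimal} to $\rho_i$. Define
\[M^+=\prod_{j-t<i\leq j}\frac{\rho_i(d_i\mid p_{i-1})}{\rho(d_i\mid a_{i-1})},\qquad M^-=\prod_{j-t<i\leq j}\frac{\rho_i(d_i\mid p_i)}{\rho(d_i\mid a_i)},\]
with the convention that $\rho_i(\cdot\mid p)=0$ if $p$ has mass zero. By \eqref{e:EL} and \eqref{e:minimal},
\begin{equation}\label{e:gain}
\E'\log M^++\E'\log M^-=\sum_i(\kappa(\rho_i)-\kappa)\geq\sqrt t/4.
\end{equation}

On the other hand,
\[\omega\,\E'M^+\leq\E\int_{p_{j-u}\in\Sigma}M^+\,dm_{x_{j-u}}.\]
The distribution of $(p_{j-u},\ldots,p_{i-1})$ under $m_{x_{j-u}}$ can be computed in the field $\C(x_{j-u},\ldots,x_{i-1})$, so it depends only on the steps before step $i$. Given those steps, $d_i$ has law $\rho(\cdot\mid a_{i-1})$. So we may integrate out the factors of $M^+$ one at a time, starting from $i=j$, and each contributes at most $1$. This gives $\omega\,\E'M^+\ll|\Sigma|$.

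The same argument with time reversed, using $m_{x_j}$ and $p_j\in\Sigma$, gives $\omega\,\E'M^-\ll|\Sigma|$. By Jensen's inequality and \eqref{e:gain}, we conclude $e^{\sqrt t/4}\ll(|\Sigma|/\omega)^2$.
\end{proof}

Let $\Theta_j=\sum_{u\leq1300s}\omega_{j,u}$. Using $\omega_{j,u}\ll1$ for $u\leq\log^3N$, and Lemma~\ref{l:return} for larger $u$, we obtain
\begin{equation}\label{e:occupation}
\E\,\Theta_j\ll\log^3N.
\end{equation}
The point is that this bound does not depend on $s$.

\subsection{Counting paths}
Fix a vertex $x_0$ on the side of $X$, and take all lifts to pass through it at time $0$. For a vertex $x$ on the side of $X$ and $p\in X$, let
\[\sigma(x,p)=m_x\{w:x(w)=p,\text{ and $w$ separates $x$ and $x_0$}\}.\]
Call $x$ \defn{light} if $\sum_{p\in\Sigma\cap X}\sigma(x,p)\leq N^{1/2}$. In particular $x_0$ is light. Call a path of length $6k$ from $x_0$ \defn{good} if its labels lie in $D$ and at most $k/4$ of the vertices $x_6,x_{12},\ldots,x_{6k}$ fail to be light.

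\begin{lemma}\label{l:paths}
At most $O(1)^kN^{6k-k/8}$ good paths of length $6k$ end at any given vertex.
\end{lemma}
\begin{proof}
Let $T(x,x')$ be the number of paths of length $6$ from $x$ to $x'$ with labels in $D$, and let $T_0$ be the restriction of this matrix to pairs of light vertices. The row and column sums of $T$ are $O(N^6)$.

Consider such a path with distinct labels $\bar d$, and let $w$ be given by (R2). Consider the places which agree with $w$ on $\C(x,x')$. On this set $m_x$ and $m_{x'}$ are proportional, and both have total mass at least $\Delta^{-6}$. Each of these places separates $x_0$ from $x$ or from $x'$. So for some $p\in\Gamma_{\bar d}$, either $\sigma(x,p)\geq\Delta^{-6}/2$ or $\sigma(x',p)\geq\Delta^{-6}/2$.

If $x$ is light, only $O(N^{1/2})$ points $p\in\Sigma$ satisfy the first inequality. By (R3), any two tuples $\bar d$ of distinct labels with $p\in\Gamma_{\bar d}$ have an entry in common, so there are $O(N^5)$ of them. There are also $O(N^5)$ tuples with a repeated label. Hence $T_0$ is the sum of two non-negative matrices, one with row sums $O(N^{11/2})$ and one with column sums $O(N^{11/2})$.

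By Schur's test, the operator norms on $\ell^2$ satisfy $\|T_0\|\ll N^{6-1/4}$ and $\|T\|\ll N^6$. In a good path, at least $k/2$ of the $k$ blocks of length $6$ join two light vertices. Summing over the at most $2^k$ choices for these blocks gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ram}]
Let $0<j\leq1300s$ be even. A place separating $x_j$ and $x_0$ fails to be ordinary at one of the steps $1,\ldots,j$. Considering the last such step, we see that $x_j$ is light if $\Theta_j\leq N^{1/2}$.

We use the maximal ergodic inequality: for a stationary non-negative sequence, the supremum over $k$ of the average of the first $k$ terms exceeds ten times the mean with probability at most $\frac1{10}$. By \eqref{e:drift} and \eqref{e:occupation}, with probability at least $\frac12$ we have $\pi(a_0)\geq N^{-s-1}$ and
\begin{equation}\label{e:event}
\sum_{j=1}^k\Theta_{6j}\ll k\log^3N,\qquad\Bigl|\log\frac{\pi(a_{6k})}{\pi(a_0)}\Bigr|\leq180ck\log N\qquad\text{for all }k\geq1.
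\end{equation}
By \eqref{e:atom}, there is therefore $n=2^i$ with $N^{1/2}/2\leq n\leq N^{s+1}$ such that, with probability at least $i^{-2}$, we have both \eqref{e:event} and $1/2n<\pi(a_0)\leq1/n$.

Let $k=\lceil100\log n/\log N\rceil$, so that $n^{100}\leq N^k\leq n^{103}$ and $6k\leq1300s$. Let $\mathcal{W}$ be the set of walks from time $0$ to time $6k$ which occur in this event. Their lifts are good. Write $P\lesssim Q$ if $P\leq n^{C_1c}Q$ for an absolute constant $C_1$. As $N$ is large, $i^2\lesssim1$ and $O(1)^k\leq N^{ck}\lesssim1$.

The ends $a$ of the walks in $\mathcal{W}$ satisfy $1/n\lesssim\pi(a)\lesssim1/n$, so they lie in a set $A'$ of size $\lesssim n$. By \eqref{e:edge}, each of these walks has probability at most
\[\sqrt{\pi(a_0)\pi(a_{6k})}\,N^{6k(c-1)}\lesssim n^{-1}N^{-6k}.\]
Hence $|\mathcal{W}|\gtrsim nN^{6k}$.

Choose one lift of each walk in $\mathcal{W}$. There are $\lesssim N^{6k}$ paths of length $6k$ from $x_0$ with labels in $D$. At most $\Delta^{6k}$ walks have given labels and a given starting point, so each path is chosen for $\lesssim n$ walks. It follows that there are $\gtrsim N^{6k}$ good paths, each chosen for walks with $\gtrsim n$ distinct starting points. By Lemma~\ref{l:paths}, these paths have $\gtrsim N^{k/8}\geq n^{12}$ distinct endpoints $x_{6k}$.

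Let $\phi$ be a non-constant rational function on $X$ of degree $O(1)$ with no poles in $A'$. For each of these endpoints, the locus of $(\phi(x_0),\phi(x_{6k}))$ is an irreducible plane curve of degree $O(\Delta^{6k})\lesssim1$. It contains $\gtrsim n$ points of $\phi(A')\times\phi(A')$, and it arises from $\lesssim1$ endpoints. So there are $\gtrsim n^{12}$ such curves. If $c$ is a small enough absolute constant, this contradicts Theorem~\ref{t:rich}.
\end{proof}

\section{Expansion for Möbius families}\label{s:mob}
Möbius families have no ramification, and we use the places of a number field instead. Implied constants in this section are absolute.

For $g_1,g_2,g_3\in\SL_2$, put $\gamma_1=g_2^{-1}g_1$, $\gamma_2=g_3^{-1}g_1$ and
\[s=\det(\gamma_1\gamma_2-\gamma_2\gamma_1)=2-\tr[\gamma_1,\gamma_2].\]
Recall that $s=0$ if and only if $\gamma_1$ and $\gamma_2$ have a common fixed point, that is, the graphs of $g_1,g_2,g_3$ have a common point. If $x,y,z$ are the traces of $\gamma_1,\gamma_2,\gamma_1\gamma_2$, then $s=4-x^2-y^2-z^2+xyz$.

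\begin{lemma}\label{l:P}
There is $P\in s\cdot\Z[x,y,z]$ such that:
\begin{enumerate}[(i)]
\item $|P|\leq2^{-8}$ whenever $x$, $y$, $z$ and $2-s$ lie in $[-2,2]$;
\item for a Möbius family, $P(g_{d_1},g_{d_2},g_{d_3})$ does not vanish identically on $V^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u=4-x^2$, and write $u=2-\zeta-\zeta^{-1}$. Then $2-\zeta^j-\zeta^{-j}=uq_j(u)$, where $q_j\in\Z[u]$ and $q_j(0)=j^2$. Define
\[P=(s(u-s))^{28}\prod_{1\leq i<j\leq8}q_{j-i}(u)^2.\]
In (i) we have $|\zeta|=1$, and $0\leq s\leq u$ because $4s=u(4-y^2)-(2z-xy)^2$. So $s(u-s)\leq u^2/4$, and Hadamard's inequality for the Vandermonde determinant gives
\[|P|\leq4^{-28}\prod_{i<j}|\zeta^i-\zeta^j|^4\leq4^{-28}8^{16}=2^{-8}.\]

For (ii), suppose $s$ vanishes identically. Two distinct graphs meet in at most two points, and every graph passes through one of these. By irreducibility all the graphs pass through a single point, contrary to the definition of a Möbius family. If $u-s$ vanishes identically, then setting $d_3=d_1$ shows that $u$ does, and hence so does $s$. Finally, $q_j(u)\neq0$ when $d_2=d_1$.
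\end{proof}

\begin{proposition}\label{p:mob}
There is an absolute $\eps>0$ such that if $S\subseteq\SL_2(\C)$ is finite and $P$ is non-zero on all triples of distinct elements of $S$, then
\[\sum_{g\in S}|gA\cap B|\ll|S|^{1-\eps}\sqrt{|A||B|}\]
for all finite $A,B\subseteq\PP^1(\C)$. In particular, every Möbius family is $\eps$-expanding.
\end{proposition}
\begin{proof}
The last sentence follows from the first and Lemma~\ref{l:P}(ii). By specialisation, we may assume that $S$, $A$ and $B$ are defined over a number field $L$. The implied constants below do not depend on $\eps$, which we take sufficiently small.

For $S'\subseteq S$, let $\lambda(S')$ be the operator norm of the $A\times B$ matrix with entries $|\{g\in S':ga=b\}|$. We may assume $\lambda(S)>0$. Replace $S$ by a non-empty subset maximising $\lambda(S')/|S'|^{1-\eps}$, and put $N=|S|$ and $\lambda=\lambda(S)$. Then $N^{1-\eps}\leq\lambda\leq N$, so it suffices to bound $N$. Suppose $N$ is large.

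Take non-negative unit singular vectors $\xi,\xi'$ for $\lambda$, and give each triple $(a,g,b)$ with $ga=b$ the probability $\xi(a)\xi'(b)/\lambda$. The laws of $a$ and $b$ are $\mu=\xi^2$ and $\mu'=\xi'^2$. The matrix has entries at most $2$ and row and column sums at most $N$, so $\mu$ and $\mu'$ have atoms at most $2N/\lambda^2$. This is less than $\eta:=N^{-1/10}$.

Let $\nu$ be the law of $g$. By maximality, $\nu(S')\leq\theta^{1-\eps}$ for any $S'\subseteq S$ of density $\theta$. Applying this to $S\setminus\{g\}$ gives $\nu(g)\geq(1-\eps)/N$. Let $\mu_g$ and $\mu'_g=g_*\mu_g$ be the laws of $a$ and $b$ given $g$. From now on, $\E$ and $\Pr$ refer to a \emph{uniformly} random element of $S$, or triple of distinct elements. Maximality also gives, for $\phi\geq0$ on $A$,
\begin{equation}\label{e:hyper}
(1-\eps)\,\E\bigl[1_{S'}(g)\mu_g(\phi)\bigr]\leq\sum_{g\in S'}\nu(g)\mu_g(\phi)\leq\theta^{1-\eps}\mu(\phi^2)^{1/2}.
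\end{equation}
For a subset $H$ of the projective line let $m(H)=\min(\mu(H),1-\mu(H))$, and define $m_g,m',m'_g$ similarly.

\begin{claim}\label{c:conc}
For every $H$ the following hold, as do their analogues for $\mu'$.
\begin{enumerate}[(i)]
\item $\Pr[\mu_g(H)>4\mu(H)^{1/4}]\leq2^{-1/\eps}\mu(H)^{1/4\eps}$, and this event is empty if $\mu(H)<\eta$.
\item $\E|\mu_g(H)-\mu(H)|\ll\sqrt\eps$.
\item $\Pr[m_g(H)\geq m(H)/2]\geq m(H)^2/8$.
\end{enumerate}
\end{claim}
\begin{proof}
For (i), take $\phi=1_H$ in \eqref{e:hyper}; if $\mu(H)<\eta$, the bound is less than $1/N$. For (ii), take $\phi=1\pm\sqrt\eps(1_H-\mu(H))$, let $S'$ be the set where $\mu_g(\phi)>1$, and use $\theta^{1-\eps}\leq\theta+\eps$.

For (iii), assume $\mu(H)=m\leq\frac12$. The set of $g$ with $\mu_g(H)\geq m/2$ has $\nu$-measure at least $m/2$, and hence density at least $m^2/4$. By \eqref{e:hyper}, the set of $g$ with $\mu_g(H)>\frac34$ has density at most $(1.9m)^{1/2\eps}\leq m^2/8$.
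\end{proof}

Fix a place of $L$. If it is archimedean, let $\iota=1$ and work in $\C$ with the usual absolute value. Otherwise let $\iota=0$ and work in the completion, with uniformiser $\varpi$. We will show that
\begin{equation}\label{e:local}
\E\log|P(g_1,g_2,g_3)|\leq-\iota/2.
\end{equation}
Summed over the places, this contradicts the product formula.

A \defn{disc} is a set $\{x:|x-x_0|\leq t\}$, with $t$ in the value group, or the complement of such a set in $\PP^1$. The set of discs has a measure $dH$ invariant under $\SL_2$ and under complementation. In the archimedean case this is the Crofton measure $dx_0\,dt/\pi t^3$, where $dx_0$ is area (see \cite{Rob}). Otherwise it is $\log|\varpi|^{-1}$ times counting measure. We use two properties.
\begin{enumerate}[(a)]
\item For $T>1$ in the value group, the discs containing $0$ but not $\infty$ with radius in $[1,T)$ have measure $\log T$.
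\item The discs containing $0$ and $p$ but neither $q$ nor $\infty$ have measure at most $\log^+|q/p|+2\iota$.
\end{enumerate}
Both are immediate, except for (b) in the archimedean case, where the measure is at most $\int_{|p|/2}^\infty\min(1,|q|/t)\,dt/t$.

Let $\M=\int_{m\geq\eta}m(H)^{20}\,dH$, and define $\M'$ using $m'$. These are finite by (b), since the atoms are smaller than $\eta$. Inverting all elements of $S$ exchanges $\mu$ with $\mu'$ and leaves $P$ unchanged, so we may assume $\M'\leq\M$. For $\gamma\in\SL_2$, let $\tau(\gamma)$ be twice the logarithm of the largest absolute value of an eigenvalue. For a triple $g_1,g_2,g_3$, let $\tau$ be the maximum of this quantity over $\gamma_1$, $\gamma_2$, $\gamma_1\gamma_2$ and $[\gamma_1,\gamma_2]$.

\begin{claim}\label{c:tau}
$\E\,\tau\ll\eps^{1/10}\M$.
\end{claim}
\begin{proof}
Let $t_0=4\eta^{1/4}\leq\frac14$. Define $\chi(t)=\frac12\bigl((t-t_0)_+/(\frac12-t_0)\bigr)^{100}$ on $[0,\frac12]$, and extend it by $\chi(1-t)=1-\chi(t)$. Then $\chi$ is $O(1)$-Lipschitz and $\chi(t)\leq(2t)^{100}$. By Claim~\ref{c:conc}(i) and (ii), the quantity $\E|\chi(\mu_g(H))-\chi(\mu(H))|$ vanishes if $m(H)<\eta$, and is always $\ll\min(\sqrt\eps,m(H)^{25})\leq\eps^{1/10}m(H)^{20}$. The same holds for $\mu'$. Since $\mu_g(H)=\mu'_g(gH)$, we deduce
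\[\E\int|\chi(\mu(H))-\chi(\mu'(gH))|\,dH\ll\eps^{1/10}\M.\]
Let $\ell(\gamma)=\int|\chi(\mu(\gamma H))-\chi(\mu(H))|\,dH$. This is symmetric and subadditive, and we have just shown that $\E\,\ell(\gamma_i)\ll\eps^{1/10}\M$.

It remains to see that $\tau(\gamma)\leq\ell(\gamma)$. If $\tau(\gamma)>0$, then in a suitable co-ordinate $\gamma$ is a dilation by a factor of absolute value $e^{\tau(\gamma)}$. For almost every disc $H$ containing $0$ but not $\infty$, the sequence $(\chi(\mu(\gamma^jH)))_{j\in\Z}$ runs from $0$ to $1$. Integrating its total variation over the discs in (a), with $T=e^{\tau(\gamma)}$, gives the inequality.
\end{proof}

For $b,b'\in B$, let $\Lambda$ be the measure of the set of discs $H$ such that $b\in g_iH$ and $b'\notin g_iH$ for $i=1,2,3$.

\begin{claim}\label{c:small}
$\log|P|\leq-\Lambda+O(\tau+\iota)$.
\end{claim}
\begin{proof}
Since $P/s$ is an integer polynomial in the traces, it suffices to prove this for $s$. We may assume $b\neq b'$, and conjugate so that $g_1^{-1}b=0$ and $g_1^{-1}b'=\infty$. Let $r=\max_i|\gamma_i0|$ and $R=\min_i|\gamma_i\infty|$. By (b), $\Lambda\leq\log^+(R/r)+2\iota$. So we may assume $R/r>2^\iota$.

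Write $\gamma_i=\left(\begin{smallmatrix}\alpha_i&\beta_i\\ \beta'_i&\alpha'_i\end{smallmatrix}\right)$. Then $|\beta_i|\leq r|\alpha'_i|$ and $|\beta'_i|\leq|\alpha_i|/R$. The determinant condition gives $|\alpha_i\alpha'_i|\leq2^\iota$, and with the bound on the trace we obtain $|\alpha_i|,|\alpha'_i|\leq e^{O(\tau+\iota)}$. Hence $|\beta_i\beta'_j|\leq(r/R)e^{O(\tau+\iota)}$ for all $i,j$.

The polynomial $\det(\gamma_1\gamma_2-\gamma_2\gamma_1)$ is invariant under diagonal conjugation and vanishes on diagonal matrices. So each of its monomials is a product of diagonal entries and at least one factor $\beta_i\beta'_j$. The claim follows.
\end{proof}

\begin{claim}\label{c:overlap}
If $b$ and $b'$ are chosen with law $\mu'$, independently of each other and of the triple, then $\E\Lambda\gg\M$.
\end{claim}
\begin{proof}
Let $p(H)=\E[\mu'(gH)(1-\mu'(gH))]$. Three distinct random elements of $S$ lie in a given subset of density $\theta$ with probability at least $(\theta-2/N)_+^3$. By convexity, $\E\Lambda\geq\int(p(H)-2/N)_+^3\,dH$.

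Let $e(H)=\Pr[m'_g(gH)>4m'(gH)^{1/4}]$. By Claim~\ref{c:conc}(i) and invariance of $dH$, we have $\int e(H)\,dH\leq2^{-1/\eps}\M'$. So the discs with $e(H)\geq m(H)^2/16$ contribute at most half of $\M$.

Let $H$ be any other disc with $m(H)\geq\eta$. As $m'_g(gH)=m_g(H)$, Claim~\ref{c:conc}(iii) shows that $m'(gH)\geq(m(H)/8)^4$ with probability at least $m(H)^2/16$. So $p(H)\gg m(H)^6\geq N^{-3/5}$, and hence $(p(H)-2/N)_+^3\gg m(H)^{20}$.
\end{proof}

For small $\eps$, Claims~\ref{c:tau}--\ref{c:overlap} give $\E\log|P|\leq-c_1\M+O(\iota)$, with $c_1>0$ absolute. This proves \eqref{e:local} unless $\iota=1$ and $\M\ll1$. In that case, Lemma~\ref{l:P}(i) and compactness give $\log|P|\leq-1$ whenever $\tau$ is below some absolute constant, so that $\log|P|\leq-1+O(\tau)$ always. Now \eqref{e:local} follows from Claim~\ref{c:tau}.
\end{proof}

\section{Asymmetric Elekes-Szabó}\label{s:main}
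We now remove the general position assumption on $D$. Implied constants may depend on the complexity of the varieties involved. We often use the trivial bound $|U_d\cap(A\times B)|\ll\sqrt{|A||B|}$ for a finite-to-finite fibre.

\begin{lemma}\label{l:spread}
There is an absolute $c\in(0,1)$ such that the following holds. Let $U$ be a non-solvable family over $V$ with finite-to-finite fibres, and let $\tau$ be large in terms of its complexity. Suppose $Q\geq1$, and every proper irreducible subvariety of $V$ of complexity at most $\tau$ contains at most $|D|/Q$ points of $D$. Then
\[|U\cap(A\times D\times B)|\ll Q^{-c}|D|\sqrt{|A||B|}+|D|.\]
\end{lemma}
\begin{proof}
By Propositions~\ref{p:tri}, \ref{p:ram} and~\ref{p:mob} and Lemma~\ref{l:transfer}, $U$ is $c_0$-expanding for an absolute $c_0\in(0,1)$. By Remark~\ref{r:uniform}, the constant and the complexity of $\B$ are bounded.

A random element of $D^{12}$ lies in $\B$ with probability $O(1/Q)$. This follows by choosing the co-ordinates one at a time, since the fibres of a proper subvariety of $V^j$ are proper outside a proper subvariety of $V$.

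Choose $N=12\lceil Q^{1/13}\rceil$ independent random elements of $D$. Except with probability $O(N^{12}/Q)=O(1/N)$, they are distinct and avoid $\B$. Using the trivial bound in the exceptional case and taking expectations, we get
\[\frac{|U\cap(A\times D\times B)|}{|D|}\ll(N^{-c_0}+N^{-1})\sqrt{|A||B|}+1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $Q=|D|^{\eps/4r}$. We show by induction on $j$ that if $V'\subseteq V$ is irreducible of dimension at most $j$ and $D'\subseteq D\cap V'$, then
\[|U\cap(A\times D'\times B)|\ll\bigl(Q^{-c}|D'|+Q^{2j}|D|^{1-\eps}\bigr)\sqrt{|A||B|}+|D'|,\]
where the constant depends also on the complexity of $V'$. Applied to the components of $V$, this gives the theorem with $c/4$ in place of $c$.

If $V'$ is a point, or if $U$ contains a solvable family over $V'$, then $|D'|\leq|D|^{1-\eps}$ and the trivial bound suffices. Otherwise, decompose the part of $U$ over $V'$ into irreducible locally closed pieces. Each piece is either a non-solvable family over $V'$, or has fibres of size $O(1)$ outside a proper subvariety of $V'$. Choose $\tau$ large enough for Lemma~\ref{l:spread} to apply to the former pieces, and to bound the complexity of the components of the latter subvarieties.

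As long as some proper irreducible subvariety of $V'$ of complexity at most $\tau$ contains at least $|D'|/Q^2$ of the remaining points of $D'$, remove those points. This happens at most $Q^2$ times, and the inductive hypothesis covers the points removed. Let $D''$ be what is left. If $|D''|\leq|D'|/Q$, the trivial bound suffices. Otherwise each such subvariety contains at most $|D''|/Q$ points of $D''$. We then conclude by Lemma~\ref{l:spread} for the families, and by the trivial bound for the other pieces.
\end{proof}

The converse uses amenability, as in \cite{Mur}.

\begin{proposition}\label{p:converse}
Let $U$ be a solvable family over $V$. There are $\delta>0$ and a dense open set $V^\circ\subseteq V$ such that for every finite $D\subseteq V^\circ$, there are arbitrarily large $A$ and $B$ with $|A|=|B|$ and $|U\cap(A\times D\times B)|\geq\delta|A||D|$.
\end{proposition}
\begin{proof}
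In the notation of Definition~\ref{d:family}, let $R_1$ and $R_2$ be the loci of $(z,a)$ and $(g*z,b)$. For generic $d$, and hence for all $d$ in a dense open set $V^\circ$, there is $g_d\in G$ such that for all but boundedly many $z'\in Z$, the pair $(z',g_d*z')$ is related by $R_1\times R_2$ to a point of $U_d$.

The $g_d$ with $d\in D$ generate a countable solvable group. By amenability, it has a non-empty finite subset $\Phi$ with $|\Phi\cup\bigcup_{d\in D}g_d\Phi|\leq\frac32|\Phi|$. A non-identity element of $G$ fixes at most one point, so there are infinitely many free orbits. Let $Z_0$ be the union of the sets $\Phi*z_i$, for many $z_i$ in distinct free orbits. Then $|g_d*Z_0\cap Z_0|\geq|Z_0|/2$ for each $d\in D$. Take $A$ and $B$ to be the images of $Z_0$ under $R_1$ and $R_2$, enlarging the smaller one to equalise their sizes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ES}]
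The surface $S$ is a family over $\C$. As $S$ is irreducible, only $O(1)$ of the fibres $S_d$ contain an axis-parallel line, and these contribute $O(|A|+|B|)$ points. If $S$ is not solvable, remove these fibres and apply Lemma~\ref{l:spread}, with $Q$ the number of remaining elements of $D$. If $S$ is solvable, apply Proposition~\ref{p:converse} with $D$ large and $A$ much larger.
\end{proof}

\begin{example}\label{e:higher}
The birational maps $(x,y)\mapsto(x,(x-d)y)$ of $\C^2$ commute. For any finite $D$, the construction in Proposition~\ref{p:converse} with independent generic points $z_i$ gives arbitrarily large nearly invariant sets. These sets are in general position, since they meet each curve in a number of points bounded in terms of $D$ and the degree of the curve. But alternating compositions of $k$ of these maps and their inverses depend on $k$ parameters, so the family does not come from an action of an algebraic group.
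\end{example}

We have not computed our constants $c$, and the proof gives very small values.

\begin{question}
Can the factor $1/r$ be removed from the exponent in Theorem~\ref{t:main}?
\end{question}

\section{Expansion under polynomials}\label{s:poly}
It remains to identify the solvable families of polynomials.

\begin{lemma}\label{l:poly}
Let $(f_d)_{d\in V}$ be an algebraic family of non-constant polynomials, with $V$ irreducible. If $\{(a,d,f_d(a))\}$ is solvable, then there are $g,h\in\C[t]$ such that every $f_d$ has the form $g(\alpha h+\beta)$ with $\alpha,\beta\in\C$.
\end{lemma}
\begin{proof}
Work near a generic point $(a_0,d_0)$. Up to fixed local changes of co-ordinate in the source and target, $f_d$ is an element of an algebraic group $G$. So the rational vector fields $\xi_{d,v}=(\partial_vf_d/f'_d)\partial_x$ generate a finite-dimensional Lie algebra $\g$. As $f_{d_0}^{-1}\circ f_d$ lies in the local group generated by $\g$, the space $\mathfrak{h}=(f_d)_*\g$ of local vector fields does not depend on $d$.

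Let $K$ be the field generated over $\C$ by the target co-ordinate $y$ and the functions $S(y)$ with $S(y)\partial_y\in\mathfrak{h}$. Since $\g$ consists of rational fields, composition with any $f_d$ embeds $K$ in $\C(x)$. By Lüroth's theorem $K=\C(u)$, say with $y=g(u)$. So $f_d=g\circ u_d$, where $u_d=u\circ f_d$ is rational. As $f_d$ is a polynomial, $g$ has a single pole, which we may take to be $\infty$. Then $g$ and the $u_d$ are polynomials.

Write $(f_d)_*\xi_{d,v}=T(u)\partial_u$ with $T$ rational, so that $\partial_vu_d=T(u_d)$. The left side is a polynomial of degree at most $\deg u_d$, so $T$ is a polynomial of degree at most $1$. Hence the span of $1$ and $u_d$ does not depend on $d$. This proves the lemma for $d$ near $d_0$, with $h=u_{d_0}$. Finally, the map $(\alpha,\beta)\mapsto g(\alpha h+\beta)$ is proper, so its image is Zariski closed and contains every $f_d$.
\end{proof}

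Call a finite set $F\subseteq\C[x]$ \defn{$\eps$-affine} if for some $g,h\in\C[t]$, at least $|F|^{1-\eps}$ of its elements have the form $g(\alpha h+\beta)$.

\begin{theorem}
There is an absolute $c>0$ such that for every $\Delta$ there is $C$ with the following property. Let $0<\eps\leq1$, and let $F$ be a finite set of non-constant polynomials of degree at most $\Delta$ which is not $\eps$-affine. Then for every finite $A\subseteq\C$ with $|A|\geq C$,
\[|\{f(a):f\in F,\ a\in A\}|\geq C^{-1}|F|^{c\eps/\Delta}|A|.\]
\end{theorem}
\begin{proof}
Let $V$ be the variety of non-constant polynomials of degree at most $\Delta$, let $U=\{(a,f,f(a))\}$, and let $B$ be the set on the left. By Lemma~\ref{l:poly}, $F$ is not $\eps$-solvable. So Theorem~\ref{t:main} gives
\[|A||F|\ll|F|^{1-c\eps/(\Delta+1)}\sqrt{|A||B|}+|F|,\]
and the last term can be absorbed when $|A|\geq C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ER}]
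Suppose $f$ is not affine. Then $f$ depends on $x$, so $f_d=f(\cdot,d)$ is non-constant for all but $\deg f$ values of $d$. If the resulting family is not solvable, then Lemma~\ref{l:spread} gives $|A||B|\ll|B|^{1-c}\sqrt{|A||f(A,B)|}+|B|$ for $|B|\geq C$, and the required bound follows.

So suppose it is solvable, and take $g$ and $h$ from Lemma~\ref{l:poly}. Translating the variable of $g$, we may assume that it has no term of degree $\deg g-1$. Write $g(t)=g_0(t^m)$ with $m$ maximal. The affine maps preserving $g$ are then exactly the multiplications by $m$th roots of unity.

Let $k_0$ contain the coefficients of $f$, $g$ and $h$, let $d$ be generic, and write $f_d=g(\alpha h+\beta)$. Every conjugate of $(\alpha,\beta)$ over $k_0(d)$ is a multiple of it by an $m$th root of unity. So $\alpha^m$ and $\beta/\alpha$ lie in $k_0(d)$, and
\[f=g_0\bigl(r(y)(k(y)h(x)+l(y))^m\bigr)\]
with $k,l$ coprime polynomials and $r$ rational. The argument of $g_0$ is integral over $\C[x,y]$, so it is a polynomial. Since $k(y)h(x)+l(y)$ has no non-constant factor in $\C[y]$, it follows that $r$ is a polynomial. So $f$ is affine, a contradiction.

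Conversely, let $f$ be affine and $B$ finite; we may assume $h$ is non-constant. For $b\in B$ choose an $m$th root of $r(b)$, and put $\gamma_b(t)=r(b)^{1/m}(k(b)t+l(b))$. Applying the construction in Proposition~\ref{p:converse} to the non-constant $\gamma_b$, we find arbitrarily large $Z_0\subseteq\C$ with $|\bigcup_{b\in B}\gamma_b(Z_0)|\leq2|Z_0|$. Then $A=h^{-1}(Z_0)$ satisfies $|f(A,B)|\leq2|A|$.
\end{proof}

\end{document}
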